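\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\def\RR{\mathbb{R}}
\def\HH{\mathcal{H}^1}
\def\ls{\lesssim}
\def\eps{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title[Rough vortex filaments]{Pointwise estimates and well-posedness for rough vortex filaments of arbitrary circulation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the three-dimensional Navier--Stokes equations with initial vorticity carried by non-smooth curves, with no restriction on the circulation. Every $C^1$ link generates a local smooth solution, unique in a natural class. Every infinite curve whose chord-arc constant is close enough to $1$, depending on the circulation, generates a global smooth solution, stable under small perturbations in $BMO^{-1}$.
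\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a finite union of disjoint simple curves $\Gamma_j\subset\RR^3$, with arc-length parametrizations $\gamma_j:\RR\to\RR^3$ that are either injective or periodic. Let $\tau$ be the unit tangent and let $\alpha_j\in\RR$. We study the Cauchy problem
\begin{equation}\label{eq:NS}
\left\{\begin{array}{l}
u_t-\Delta u+(u\cdot\nabla)u+\nabla p=0,\quad \dv u=0,\qquad t>0,\ x\in\RR^3,\\
u(0)=u_\mu+v_0,
\end{array}\right.
\end{equation}
where $v_0$ is a divergence-free perturbation and
$$
\mu=\sum_j\alpha_j\,\tau\,\HH|_{\Gamma_j},\qquad
u_\mu(x)=-\frac1{4\pi}\int\frac{x-y}{|x-y|^3}\times d\mu(y).
$$
The measure $\mu=\curl u_\mu$ is a \emph{vortex filament} with circulations $\alpha_j$. The field $u_\mu$ grows like the inverse of $d(x)=\operatorname{dist}(x,\Gamma)$, so it has locally infinite energy and Leray's theory does not apply. It is also critical. The scaling of \eqref{eq:NS} preserves the circulations, and passing to a short time interval produces no smallness.

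For small circulations the problem was solved by Giga and Miyakawa \cite{GiM}, who need only a linear bound on the length of $\Gamma$ in balls; see also \cite{KT}. For large circulations, the planar case was settled in \cite{GW,GG}, and a point vortex near a wall was treated in \cite{DG}. Circular filaments are studied in \cite{FS,GS,LL} and helical ones in \cite{GH}, within the corresponding symmetry classes. Without symmetry, the main result is due to Bedrossian, Germain and Harrop-Griffiths \cite{BGH}. They proved global well-posedness for a \emph{straight} filament with a small critical perturbation of the vorticity, and local well-posedness for a \emph{smooth} closed curve. The uniqueness class for the straight line was enlarged in \cite{BG}. As far as we know, two questions have remained open at large circulation: whether a curve of low regularity generates a solution at all, and whether curved filaments without symmetry can generate global smooth solutions. We answer both.

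Let $M\ge4$. We call $\mu$ an \emph{$M$-filament} if there are at most $M$ curves, $|\alpha_j|\le M$, and $\HH(\Gamma\cap B(x,r))\le Mr$ for all $x$ and $r$. For $\delta\in(0,1/2]$ and $R\in(0,\infty]$, we call it \emph{$(\delta,R)$-flat} if, for all $j$, $s$ and $s'$,
\begin{align}
&|\gamma_j(s)-\gamma_j(s')|\ge(1-\delta)|s-s'|\qquad\text{whenever }|s-s'|\le4R,\label{eq:F1}\\
&\Gamma\cap B(\gamma_j(s),R)\subset\gamma_j([s-2R,s+2R]).\label{eq:F2}
\end{align}
We put $a(t)=e^{t\Delta}u_\mu$ and use the Koch--Tataru norm
$$
\|u\|_{Y_T}=\sup_{0<t<T}\sqrt t\,\|u(t)\|_\infty+\sup_{x,\ r^2<T}\Big(r^{-3}\int_0^{r^2}\!\!\int_{B(x,r)}|u|^2\,dy\,dt\Big)^{1/2}.
$$
Recall that $\|e^{t\Delta}v_0\|_{Y_\infty}$ is an equivalent norm on $BMO^{-1}$. A \emph{mild solution} is an element of $Y_T$ satisfying the Duhamel formula \eqref{eq:Duhamel} below.

\begin{theorem}\label{thm:main}
For every $M\ge4$ there are $\eps_0,C>0$ such that, for each $\eps\in(0,\eps_0]$, the following holds with some $\delta=\delta(M,\eps)>0$. Let $\mu$ be a $(\delta,R)$-flat $M$-filament, let $0<T\le\delta R^2$, and let $\|e^{t\Delta}v_0\|_{Y_T}\le\delta$. Then \eqref{eq:NS} has a mild solution $u$ on $(0,T)$ with $\|u-a\|_{Y_T}\le\eps$, and no other mild solution satisfies $\|u-a\|_{Y_T}\le\eps_0$. It is smooth for $t>0$, and the map $e^{t\Delta}v_0\mapsto u$ is Lipschitz in $Y_T$. If $v_0=0$, then
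\begin{equation}\label{eq:pointwise}
|u-a|\le\min\Big\{\frac{\eps}{\sqrt t+d(x)},\ \frac{C\sqrt t}{(\sqrt t+d(x))^2}\Big\},\qquad|\nabla u-\nabla a|\le\frac\eps t .
\end{equation}
\end{theorem}

The case $R=T=\infty$ is allowed. Thus, for every circulation, a single curve satisfying \eqref{eq:F1} with $R=\infty$ and small $\delta$ generates a global smooth solution. Examples are all Lipschitz graphs of small slope, including polygonal lines. For two rays forming a slightly bent line and $v_0=0$, the solution is self-similar, by uniqueness. Such data are not small perturbations of a straight filament: near a point of $\Gamma$ off the line, the difference still carries the full circulation.

For $C^1$ curves the flatness assumption is automatic, and the uniqueness class can be described without any smallness. Below, $\tau(x)$ is the tangent at a point of $\Gamma$ nearest to $x$.

\begin{theorem}\label{thm:C1}
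Let $\Gamma$ consist of finitely many disjoint simple closed $C^1$ curves, with arbitrary circulations, and let $v_0=0$. For some $T>0$, problem \eqref{eq:NS} has a mild solution on $(0,T)$ such that
\begin{enumerate}
\item[(a)] $(\sqrt t+d(x))\,|u(t,x)|$ is bounded;
\item[(b)] for every $\Lambda>0$, \ $\sup_{d(x)\le\Lambda\sqrt t}\,t\,|(\tau(x)\cdot\nabla)u(t,x)|\to0$ as $t\to0$.
\end{enumerate}
Any two mild solutions satisfying {\rm(a)} and {\rm(b)} coincide on their common interval of existence. Moreover, $u(t)\in L^2(\RR^3)$ for $0<t<T$.
\end{theorem}

Some structure of the data is needed for such results, since uniqueness can fail for large data in $BMO^{-1}$ \cite{CP}. The numerical results of \cite{AGKR} suggest that it can fail even when the data are bounded by $C/d(x)$ and $\Gamma$ is a line.

Our method comes from the work of Jakubowski and Serafin \cite{JS} on the critical fractal Burgers equation. They removed a smallness assumption from pointwise estimates by combining two facts. The Duhamel kernel reproduces the expected bound, and the large coefficient is small outside a self-similar ball. The outer region is then absorbed and only the ball matters. Here the expected bound is $(\sqrt t+d(x))^{-1}$, and the ball becomes the tube $d(x)\le\Lambda\sqrt t$. Unlike in \cite{JS}, no solution is given in advance, so we must also control the tube. We do this by a blow-up argument in the style of \cite{Si} and a Liouville theorem for the straight filament. The latter rests on the planar structure found by Gallay and Wayne \cite{GW}. The idea that perturbations constant along the axis decide the stability of a vortex column is due to \cite{GaM,BGH}.

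Section 2 contains estimates of $a$ and the Duhamel formula. In Section 3 we reduce the linearized problem to the tube, and in Section 4 we prove the Liouville theorem. Sections 5 and 6 contain the proofs of the two theorems.

\section{Preliminaries}

\subsection{Notation}
Throughout, $\mu$ is an $M$-filament. The constants implied by $\ls$ depend only on $M$ and on the exponents involved, unless we say otherwise. Let
$$
\rho(t,x)=\frac{\sqrt t}{\sqrt t+d(x)}\in(0,1],\qquad\|w\|_{X_\sigma}=\operatorname*{ess\,sup}_{0<t<T,\ x\in\RR^3}\sqrt t\,\rho(t,x)^{-\sigma}|w(t,x)|,\quad\sigma\ge0 .
$$
The Banach spaces $X_\sigma$ decrease as $\sigma$ grows. The \emph{zoom} at $(t_0,x_0)$ replaces $w$ by $\sqrt{t_0}\,w(t_0t,x_0+\sqrt{t_0}\,x)$, the set $\Gamma$ by $(\Gamma-x_0)/\sqrt{t_0}$, and $(R,T)$ by $(R/\sqrt{t_0},T/t_0)$. It preserves $\alpha_j$, $M$, $\delta$, the norms of $X_\sigma$ and $Y_T$, and the equations.

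\subsection{Properties of $a(t,x)$}
Let $g(t,x)$ be the heat kernel in $\RR^3$ and let $N(t,\cdot)=g(t,\cdot)*(4\pi|\cdot|)^{-1}$. Then
\begin{equation}\label{eq:a}
a(t,x)=\int\nabla N(t,x-y)\times d\mu(y),\qquad|\nabla^mN(t,x)|\ls(\sqrt t+|x|)^{-1-m}.
\end{equation}
If $\Gamma$ is the $x_3$-axis and the circulation is $\alpha$, then $a=\alpha\Theta$, where
$$
\Theta(t,x)=\frac{(-x_2,x_1,0)}{2\pi r^2}\big(1-e^{-r^2/4t}\big),\qquad r^2=x_1^2+x_2^2,
$$
is the Oseen column.

\begin{lemma}\label{lem:basic}
For $\theta\in(0,2)$, $x\in\RR^3$ and $r>0$,
\begin{equation}\label{eq:vol}
\int_{B(x,r)}d(y)^{-\theta}\,dy\ls r^{3-\theta}.
\end{equation}
Moreover, $\|a\|_{X_1}\ls1$ and $\|w\|_{X_0}\le\|w\|_{Y_T}\ls\|w\|_{X_1}$.
\end{lemma}

\begin{proof}
Let $h\le r$ and take a maximal $h$-separated subset of $\Gamma_j\cap B(x,2r)$. If it has more than one point, then the balls of radius $h/2$ about its points are disjoint, lie in $B(x,3r)$, and each contains a length at least $h/2$ of $\Gamma_j$. So these subsets have at most $M+6Mr/h$ points in total, and $|\{y\in B(x,r):d(y)<h\}|\ls rh^2$. Summing over $h=2^{-i}r$ gives \eqref{eq:vol}.

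Put $D=\sqrt t+d(x)$. For $y\in\Gamma$ we have $\sqrt t+|x-y|\ge(D+|x-y|)/2$. Hence \eqref{eq:a} and the length bound give $|a(t,x)|\ls\sum_{i\ge0}(2^iD)^{-2}\,2^iD\ls1/D$. Finally, $t^{-1}\rho^2\le t^{-1/2}/d$, and by \eqref{eq:vol} the integral of this function over $(0,r^2)\times B(x,r)$ is $\ls r^3$.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $\mu_k$ be $(\delta_k,R_k)$-flat $M$-filaments with $\delta_k\to0$, $R_k\to\infty$ and $\sup_kd_k(0)<\infty$. Then, along a subsequence, $d_k\to d$, $a_k\to a$ and $\nabla a_k\to\nabla a$ pointwise, where $d$ and $a$ correspond to a straight filament with circulation $\alpha\in[-M,M]$.
\end{lemma}

\begin{proof}
Choose a curve $\gamma_k$ of $\mu_k$, with circulation $\alpha_k$, parametrized so that $\gamma_k(0)$ stays bounded. Along a subsequence, $\alpha_k\to\alpha$, $\gamma_k\to\gamma$ locally uniformly, and $\gamma_k'\to\gamma'$ weakly-$*$. By \eqref{eq:F1}, $|\gamma(s)-\gamma(s')|=|s-s'|$, so $\gamma$ is a straight line. By \eqref{eq:F1} and \eqref{eq:F2}, for large $k$ the part of $\mu_k$ in any fixed ball is carried by $\gamma_k(I)$, with $I$ a fixed bounded interval. Therefore $d_k\to d$ and
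$$
\int\varphi\,d\mu_k\to\alpha\int\varphi(\gamma(s))\gamma'(s)\,ds,\qquad\varphi\in C_c(\RR^3).
$$
For $L\ge1$, the region $|x-y|>L$ contributes $O(1/L)$ to the integrals giving $a_k$ and $\nabla a_k$, uniformly in $k$. This proves the remaining claims.
\end{proof}

\subsection{Duhamel formula}
Let $O_{ij}=\delta_{ij}g+\partial_i\partial_jN$ be the Oseen tensor, and define
$$
B(u,v)_i(t,x)=-\sum_{j,l}\int_0^t\!\!\int_{\RR^3}\partial_lO_{ij}(t-s,x-y)\,u_l(s,y)\,v_j(s,y)\,dy\,ds .
$$
The Duhamel formula for \eqref{eq:NS} is
\begin{equation}\label{eq:Duhamel}
u=a+e^{t\Delta}v_0+B(u,u).
\end{equation}
Both $|\nabla O|$ and $|\nabla g|$ are bounded by a multiple of
$$
K(t,x)=(\sqrt t+|x|)^{-4},\qquad\text{and}\qquad\int K(t,x)\,dx=c\,t^{-1/2}.
$$
We use three known facts.

\begin{enumerate}
\item[(K1)] $\|B(u,v)\|_{Y_T}\le C\|u\|_{Y_T}\|v\|_{Y_T}$, with $C$ independent of $T\in(0,\infty]$ \cite{KT}.
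\item[(K2)] A mild solution is smooth for $t>0$, and $t^{l+(m+1)/2}\|\partial_t^l\nabla^mu(t)\|_\infty$ is bounded in terms of $l$, $m$ and $\|u\|_{X_0}$. This is \cite[Proposition 4.1]{KNSS}, applied from an initial time comparable to $t$.
\item[(K3)] Let $\omega\in C((0,T);L^1\cap L^\infty(\RR^2))$ solve the planar vorticity equation. If $\omega$ is bounded in $L^1$ and $\omega(t)$ converges weakly to $\alpha\delta_0$ as $t\to0$, then $\omega=\alpha(4\pi t)^{-1}e^{-|x|^2/4t}$ \cite[Proposition 1.3]{GW}.
\end{enumerate}

We also need two elementary observations. First,
\begin{equation}\label{eq:BTheta}
B(\Theta,\Theta)=0 .
\end{equation}
Indeed, $\dv(\Theta\otimes\Theta+\Pi I)=0$ for a function $\Pi(t,r)$ that is bounded for each $t>0$. We integrate by parts, using $|O(t,x)|\ls|x|^{-3}$ and $\sum_j\partial_jO_{ij}=0$.

Second, suppose that $b,c,w\in X_0$ satisfy $w=B(b,w)+B(w,c)$, and that $w=0$ on $(0,t_0)$. Then $\|w(t)\|_\infty\le C\int_{t_0}^t(t-s)^{-1/2}\|w(s)\|_\infty\,ds$, so $w=0$ on $(0,T)$ by the singular Gronwall lemma \cite[Section 7.1]{He}. We call this \emph{forward uniqueness}. It applies in particular to the difference of two mild solutions.

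Finally, we denote the linearization at $a$ by
$$
Lw=B(a,w)+B(w,a).
$$

\section{Behaviour of solutions far from the filament}

The next inequality plays the role that the Chapman--Kolmogorov equation has in \cite{JS}.

\begin{lemma}\label{lem:CK}
Let $\sigma\in[1,3)$. For $0<s<t$ and $x\in\RR^3$,
$$
\int_{\RR^3}K(t-s,x-y)\,\rho(s,y)^\sigma\,dy\ls(t-s)^{-1/2}\Big(\frac st\Big)^{1/2}\rho(t,x)^\sigma .
$$
\end{lemma}

\begin{proof}
Let $D=\sqrt t+d(x)$ and $\theta=\max\{1,\sigma-1\}$. Then $1\le\theta<2$ and $\theta\le\sigma\le1+\theta$. We have $\rho(s,y)^\sigma\le s^{\theta/2}d(y)^{-\theta}$. By \eqref{eq:vol} on dyadic annuli, the region $|x-y|>D/2$ contributes at most a multiple of
$$
s^{\theta/2}D^{-1-\theta}=t^{-1/2}(s/t)^{\theta/2}\rho(t,x)^{1+\theta},
$$
which is admissible.

Now let $|x-y|\le D/2$. If $d(x)\ge2\sqrt t$, then $d(y)\ge D/6$. Hence $\rho(s,y)^\sigma\ls(s/t)^{\sigma/2}\rho(t,x)^\sigma$, and it remains to integrate $K$. If $d(x)<2\sqrt t$, then $\rho(t,x)>1/3$. For $s\ge t/2$ we simply use $\rho(s,y)\le1$. For $s<t/2$ we use $K\ls t^{-2}$ and \eqref{eq:vol} with exponent $1$, which give the bound $t^{-2}\sqrt s\,D^2\ls t^{-1/2}(s/t)^{1/2}$.
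\end{proof}

\begin{cor}\label{cor:bil}
{\rm(i)} If $\sigma,\sigma'\ge0$ and $1\le\sigma+\sigma'<3$, then
$$
\|B(u,v)\|_{X_{\sigma+\sigma'}}\ls\|u\|_{X_\sigma}\|v\|_{X_{\sigma'}} .
$$
In particular, $L$ maps $X_\sigma$ boundedly into $X_{\sigma+1}$ for $0\le\sigma<2$.

{\rm(ii)} In the setting of Lemma \ref{lem:limit}, let $u_k,v_k$ be uniformly bounded in the spaces $X_1$ of $\mu_k$, with $T=1$. Suppose that $u_k\to u$ pointwise and that $v_k\to v$ weakly-$*$ in $L^\infty((s_0,1)\times\RR^3)$ for every $s_0>0$. Then $u$ and $v$ belong to the space $X_1$ of the limit line, and at every point of $(0,1]\times\RR^3$,
$$
B(u_k,v_k)\to B(u,v),\qquad B(v_k,u_k)\to B(v,u).
$$
\end{cor}

\begin{proof}
Part (i) follows from Lemma \ref{lem:CK}, since $\int_0^t(t-s)^{-1/2}s^{-1/2}ds=\pi$. In (ii), the bounds on $u$ and $v$ follow from $\rho_k\to\rho$. Fix $(t,x)$ and $s_0<t/2$. By Lemma \ref{lem:CK}, the times $s<s_0$ contribute $O(\sqrt{s_0}/t)$ uniformly in $k$. On $(s_0,t)\times\RR^3$, the product of the kernel and $u_k$ converges in $L^1$ by dominated convergence, and we pair it with $v_k$.
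\end{proof}

\begin{lemma}\label{lem:grad}
Let $\sigma\in[1,3)$ and let $w\in X_\sigma$ satisfy $w=B(b,w)+B(w,c)$. Suppose that $t^{(m+1)/2}(|\nabla^mb|+|\nabla^mc|)$ is bounded for each $m\ge0$. Then $t^{(m+1)/2}\rho^{-\sigma}|\nabla^mw|$ is bounded for each $m\ge0$.
\end{lemma}

\begin{proof}
After a zoom, it is enough to estimate the derivatives at $t=1$. For $t\in(1/2,1]$, the function $w(t)$ is the sum of $e^{(t-1/2)\Delta}w(1/2)$ and the Duhamel integral over $(1/2,t)$. For $0<|h|\le1$ let
$$
n(t)=\sup_x\frac{|w(t,x+h)-w(t,x)|}{|h|\,\rho(1,x)^{\sigma}}<\infty .
$$
For $s\in[1/2,1]$, the weight $\rho(s,x+h)$ is comparable to $\rho(1,x)$. We move the difference quotient onto the heat kernel in the first term and onto the products in the second. Lemma \ref{lem:CK} then gives
$$
n(t)\le C(t-\tfrac12)^{-1/2}+C\int_{1/2}^t(t-s)^{-1/2}\big(n(s)+1\big)\,ds,
$$
with $C$ independent of $h$. The singular Gronwall lemma bounds $n(1)$, which is the case $m=1$. For larger $m$, apply the same argument inductively to $\nabla^{m-1}w$. The additional terms involve only derivatives that are already bounded.
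\end{proof}

The operator $L$ is large when the circulation is large, but it is small outside a parabolic tube. This gives the following reduction.

\begin{prop}\label{prop:tube}
There is $\Lambda=\Lambda(M)$ such that, for all $w\in X_1$,
$$
\|w\|_{X_1}\le2\|w-Lw\|_{X_1}+2(1+\Lambda)\sup_{t<T,\ d(x)\le\Lambda\sqrt t}\sqrt t\,|Lw(t,x)| .
$$
\end{prop}

\begin{proof}
By Corollary \ref{cor:bil}, $\sqrt t\,\rho^{-1}|Lw|\le C_0\,\rho\,\|w\|_{X_1}$ with $C_0=C_0(M)$. Take $\Lambda=2C_0$. Outside the tube, $C_0\rho\le1/2$. Inside the tube, $\rho^{-1}\le1+\Lambda$. Hence
$$
\|w\|_{X_1}\le\|w-Lw\|_{X_1}+\tfrac12\|w\|_{X_1}+(1+\Lambda)\sup_{d(x)\le\Lambda\sqrt t}\sqrt t\,|Lw|,
$$
and the middle term is absorbed.
\end{proof}

\begin{cor}\label{cor:extract}
Let $\mu_k$ be $(\delta_k,R_k)$-flat $M$-filaments, with $\delta_k\to0$ and $T_k\le\delta_kR_k^2$. Let $w_k$ be defined on $(0,T_k)$, with $\|w_k\|_{X_1}=1$ and $\|w_k-L_kw_k\|_{X_1}\to0$. Then there are points $(t_k,x_k)$, $t_k<T_k$, such that a subsequence of the zooms of $w_k$ at these points converges in distributions on $(0,1)\times\RR^3$ to a \emph{nonzero} solution $w\in X_1$ of $w=Lw$ for a straight filament.
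\end{cor}

\begin{proof}
For large $k$, Proposition \ref{prop:tube} gives points with $d_k(x_k)\le\Lambda\sqrt{t_k}$ and $\sqrt{t_k}\,|L_kw_k(t_k,x_k)|\ge c:=1/(4+4\Lambda)$. Zoom at these points and keep the same notation. Now $d_k(0)\le\Lambda$ and $R_k\ge\delta_k^{-1/2}$, so Lemma \ref{lem:limit} applies. Along a further subsequence, $w_k\to w$ weakly-$*$ on every strip $(s_0,1)\times\RR^3$. By Corollary \ref{cor:bil}(ii), $w\in X_1$ and $L_kw_k\to Lw$ at every point of $(0,1]\times\RR^3$, boundedly on each strip. Thus $w=Lw$ almost everywhere and $|Lw(1,0)|\ge c$. The last inequality shows that $w\ne0$.
\end{proof}

\section{The straight filament}

In this section $\Gamma$ is the $x_3$-axis, $a=\alpha\Theta$ and $T=1$. Constants may depend on $\alpha$ and on the solution. We begin with solutions that are constant along the axis. The parameter $\kappa$ below lets us treat the linear and the nonlinear equation together.

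\begin{lemma}\label{lem:2D}
Let $\kappa\in\{0,1\}$. If $w\in X_1$ is independent of $x_3$ and $w=Lw+\kappa B(w,w)$, then $w=0$.
\end{lemma}

\begin{proof}
Put $b=a+\kappa w$, so that $w=B(b,w)+B(w,a)$. The fields $w$ and $b$ are divergence-free. By Corollary \ref{cor:bil}, $w\in X_2\subset X_{3/2}$, and then $w\in X_{5/2}$. If $\kappa=1$, then $b$ is a mild solution by \eqref{eq:BTheta}, so (K2) applies to it. In both cases Lemma \ref{lem:grad} gives
\begin{equation}\label{eq:52}
|\nabla^mw|\ls t^{-(m+1)/2}\rho^{5/2},\qquad m\ge0 .
\end{equation}
From now on we regard all functions as defined on $\RR^2$, and write $w=(w',w_3)$. By \eqref{eq:52}, $\|w(t)\|_{L^1(\RR^2)}\ls\sqrt t$.

The term $\partial_l\partial_3\partial_jN$ in $\partial_lO_{3j}$ integrates to zero in $y_3$, and $a_3=0$. Hence $\partial_tw_3+b'\cdot\nabla w_3=\Delta w_3$. The norm $\|w_3(t)\|_{L^1}$ is therefore nonincreasing. It tends to $0$ as $t\to0$, so $w_3=0$.

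Let $\eta=\partial_1w_2-\partial_2w_1$ and $g_2=(4\pi t)^{-1}e^{-r^2/4t}$. Then $|\eta|\ls t^{-1}\rho^{5/2}$, $\int\eta\,dx=0$, and
\begin{equation}\label{eq:eta}
\partial_t\eta-\Delta\eta+b'\cdot\nabla\eta=-\alpha\,w'\cdot\nabla g_2 .
\end{equation}
Since $w'$ is divergence-free and decays, it is the Biot--Savart field of $\eta$. So it suffices to prove that $\eta=0$.

Let $\kappa=1$. Then $\omega=\alpha g_2+\eta$ solves the planar vorticity equation, is continuous in $L^1\cap L^\infty$, and is bounded in $L^1$. It converges weakly to $\alpha\delta_0$, because $w'(t)\to0$ in $L^1$. By (K3), $\eta=0$.

Let $\kappa=0$. We first show that $\eta$ has Gaussian decay. The radial functions $\Phi=t^{-1}e^{-r^2/5t}$ and $\Psi=t^{1/8}r^{-5/2}$ are annihilated by $\Theta\cdot\nabla$. For $r\ge8\sqrt t$,
$$
(\partial_t-\Delta)\Phi=\Big(\frac{r^2}{25t}-\frac15\Big)\frac\Phi t\ge\frac\Phi t,\qquad
(\partial_t-\Delta)\Psi=\Big(\frac1{8t}-\frac{25}{4r^2}\Big)\Psi\ge0 .
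$$
The right-hand side of \eqref{eq:eta} is bounded by a multiple of $\Phi/t$. We also have $|\eta|\ls\Phi$ for $r\le8\sqrt t$, and $|\eta(s,\cdot)|\ls s^{1/8}\Psi(s,\cdot)$ for every $s$. The maximum principle in $\{s<t<1,\ r>8\sqrt t\}$ gives $|\eta|\le C(\Phi+s^{1/8}\Psi)$ there, with $C$ independent of $s$. Letting $s\to0$, we get $|\eta|\ls\Phi$ everywhere.

Now we follow \cite{GW}. Put $\xi=x/\sqrt t$ and $\zeta=\log t$, and write
$$
\eta=t^{-1}H(\zeta,\xi),\quad w'=t^{-1/2}W(\zeta,\xi),\quad g_2=t^{-1}G(\xi),\quad\Theta=t^{-1/2}V(\xi).
$$
Equation \eqref{eq:eta} becomes
$$
\partial_\zeta H=\dv\big(G\,\nabla(H/G)\big)-\alpha V\cdot\nabla H+\tfrac\alpha2\,G\,W\cdot\xi .
$$
We have $|H|\ls e^{-|\xi|^2/5}$. Interpolating on unit discs with \eqref{eq:52} for large $m$, we see that $\nabla H$ and $\nabla^2H$ are $O(e^{-|\xi|^2/6})$. Thus $E(\zeta)=\int H^2/G\,d\xi$ is bounded on $(-\infty,0)$, and we may multiply the equation by $H/G$ and integrate by parts.

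The term with $V$ vanishes, because $\dv V=0$ and $V\cdot\nabla G=0$. So does the term with $W$. Indeed, with $\xi^\perp=(-\xi_2,\xi_1)$,
$$
\int H\,W\cdot\xi\,d\xi=\int\xi^\perp\cdot\dv\big(W\otimes W-\tfrac12|W|^2I\big)\,d\xi=0,
$$
since $\nabla\xi^\perp$ is antisymmetric and $W=O(|\xi|^{-5/2})$. As $\int H\,d\xi=0$, the Gaussian Poincar\'e inequality yields
$$
E'=-2\int G\,|\nabla(H/G)|^2\,d\xi\le-E .
$$
Hence $E(\zeta)\le e^{\zeta_0-\zeta}E(\zeta_0)$ for all $\zeta_0<\zeta$. Letting $\zeta_0\to-\infty$, we obtain $E=0$.
\end{proof}

\begin{prop}\label{prop:Liouville}
If $w\in X_1$ and $w=Lw$, then $w=0$.
\end{prop}

\begin{proof}
Suppose that $w\ne0$. Both $\rho$ and $L$ are invariant under translations in $x_3$. So the convolution of $w$ in $x_3$ with a Schwartz function is again a solution in $X_1$. Using an approximate identity with compactly supported Fourier transform, we may assume that $w\ne0$ has bounded spectrum in $x_3$. Bernstein's inequality then gives a constant $n$ such that
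$$
|\partial_3w(t,x)|\le n\sup_z|w(t,x_1,x_2,z)| .
$$

Let $m_k$ be the $X_1$ norm of $w$ on $(0,1/k)$. By forward uniqueness, $m_k>0$. Apply Corollary \ref{cor:extract} to $w_k=w/m_k$, with $T_k=1/k$ and $R_k=\infty$. We obtain a nonzero solution for a line parallel to the $x_3$-axis. On the other hand, the zoom of $w_k$ at $(t_k,x_k)$ has $x_3$-derivative bounded by $n\sqrt{t_k}\,t^{-1/2}$, and $t_k\to0$. So the limit is independent of $x_3$. This contradicts Lemma \ref{lem:2D}.
\end{proof}

By invariance under rigid motions, both results hold for every straight filament.

\section{Proof of Theorem \ref{thm:main}}

We first invert the linearized equation, uniformly over all sufficiently flat filaments.

\begin{lemma}\label{lem:inverse}
There are $\delta_1,C_1>0$, depending only on $M$, with the following property. If $\mu$ is $(\delta,R)$-flat, $\delta\le\delta_1$ and $T\le\delta R^2$, then $I-L$ is invertible on $X_1$ and on $Y_T$, and both inverses have norm at most $C_1$.
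\end{lemma}

\begin{proof}
We claim that, for suitable $\delta_1$ and $C$, all such filaments satisfy
\begin{equation}\label{eq:apriori}
\|w\|_{X_1}\le C\|w-Lw\|_{X_1},\qquad w\in X_1 .
\end{equation}
If not, there is a sequence as in Corollary \ref{cor:extract}, and its limit contradicts Proposition \ref{prop:Liouville}.

Multiplying all circulations by $\lambda\in[0,1]$ preserves the hypotheses and replaces $L$ by $\lambda L$. Thus \eqref{eq:apriori} holds for the whole family $I-\lambda L$. By the method of continuity, $I-L$ is invertible on $X_1$, with inverse of norm at most $C$.

By Lemma \ref{lem:basic} and Corollary \ref{cor:bil}, $X_1\subset Y_T\subset X_0$ and $L:X_0\to X_1$, with bounds depending only on $M$. Hence the kernel of $I-L$ in $Y_T$ lies in $X_1$ and is trivial. For $f\in Y_T$, the function $w=f+(I-L)^{-1}Lf$ solves $w-Lw=f$, and $\|w\|_{Y_T}\ls\|f\|_{Y_T}$.
\end{proof}

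Next we show that $a$ is an approximate solution.

\begin{lemma}\label{lem:source}
For every $\nu>0$ there is $\delta_2=\delta_2(M,\nu)>0$ such that $\|B(a,a)\|_{X_1}\le\nu$ whenever $\mu$ is $(\delta,R)$-flat, $\delta\le\delta_2$ and $T\le\delta R^2$.
\end{lemma}

\begin{proof}
Otherwise there are filaments with $\delta_k\to0$, and points $(t_k,x_k)$ with $t_k\le\delta_kR_k^2$, at which $\sqrt t\,|B(a_k,a_k)|>\nu\rho_k$. Since $\sqrt t\,|B(a_k,a_k)|\ls\rho_k^2$, the numbers $\rho_k(t_k,x_k)$ are bounded below. After zooming at these points, Lemma \ref{lem:limit} applies and $|B(a_k,a_k)(1,0)|$ is bounded below. By Corollary \ref{cor:bil}(ii) and \eqref{eq:BTheta}, it tends to $0$ along a subsequence, a contradiction.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:main}}]
Let $\delta\le\delta_1$. With $u=a+w$, formula \eqref{eq:Duhamel} is equivalent to
\begin{equation}\label{eq:fixed}
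w=(I-L)^{-1}\big(f+B(w,w)\big),\qquad f=e^{t\Delta}v_0+B(a,a).
\end{equation}
By (K1) and Corollary \ref{cor:bil}, $B$ has norm at most $C_2=C_2(M)$ both on $Y_T$ and on $X_1$. Put $\eps_0=1/(4C_1C_2)$. In either space, the right-hand side of \eqref{eq:fixed} is $\frac12$-Lipschitz in $w$ on the closed ball of radius $\eps_0$. If $2C_1\|f\|\le\eps_0$, it maps this ball into itself. There is then exactly one fixed point in the ball, and it satisfies $\|w\|\le2C_1\|f\|$. The fixed points for $f$ and $\tilde f$ differ by at most $2C_1\|f-\tilde f\|$.

By Lemmas \ref{lem:basic} and \ref{lem:source}, $2C_1\|f\|_{Y_T}\le\eps$ when $\delta$ is small. This proves existence, uniqueness and Lipschitz dependence. Smoothness follows from (K2).

Now let $v_0=0$. We can also solve \eqref{eq:fixed} in $X_1$, and the fixed point satisfies $\|w\|_{X_1}\le2C_1\nu$, where $\nu$ is as small as we wish. For small $\nu$ it lies in the $\eps_0$-ball of $Y_T$, so it is the solution found above. This gives the first bound on $u-a$ in \eqref{eq:pointwise}. The second follows from $w=B(u,u)$, $\|u\|_{X_1}\ls1$ and Corollary \ref{cor:bil}. Finally, (K2) and \eqref{eq:a} give $\|\nabla^2w(t)\|_\infty\ls t^{-3/2}$. Therefore
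$$
\|\nabla w(t)\|_\infty\ls\|w(t)\|_\infty^{1/2}\|\nabla^2w(t)\|_\infty^{1/2}\ls\sqrt\nu\,/t,
$$
and the gradient bound follows after decreasing $\delta$ once more.
\end{proof}

\section{Proof of Theorem \ref{thm:C1}}

\begin{proof}[{\bf Proof of Theorem \ref{thm:C1}}]
Fix $\delta\in(0,1/2]$. Since the tangent is uniformly continuous, \eqref{eq:F1} holds for some $R_0$. By compactness, two points that lie on different curves, or on the same curve at arc distance at least $2R_0$, are at distance at least some $c>0$. Hence $\mu$ is $(\delta,R(\delta))$-flat with $R(\delta)=\min\{R_0,c\}$. Taking $\delta=1/2$ and using that the total length is finite, we see that $\mu$ is an $M$-filament for some $M$.

Consider points $(t_k,x_k)$ with $t_k\to0$ and $d(x_k)/\sqrt{t_k}$ bounded. We may choose $\delta_k\to0$ so slowly that $t_k\le\delta_kR(\delta_k)^2$. Then Lemma \ref{lem:limit} applies to the zooms at these points. Let $e$ be the direction of the limit line. By uniform continuity of the tangent,
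\begin{equation}\label{eq:tangent}
\tau(x_k+\sqrt{t_k}\,x)\to e\qquad\text{for every }x\in\RR^3 .
\end{equation}

\emph{Existence.} Theorem \ref{thm:main} with $\eps=\eps_0$ gives a solution $u$, and (a) follows from \eqref{eq:pointwise}. For smaller $\eps$ it gives solutions on shorter intervals, which coincide with $u$ by uniqueness. Hence $t\|\nabla u(t)-\nabla a(t)\|_\infty\to0$ as $t\to0$, and it suffices to verify (b) for $a$. If (b) failed for $a$ along some sequence of points, then Lemma \ref{lem:limit} and \eqref{eq:tangent} would produce an Oseen column that is not constant along its axis. This is impossible. Since $\mu$ is finite and $\Gamma$ is compact, \eqref{eq:a} and \eqref{eq:pointwise} give $|u(t,x)|\le C_t(1+|x|)^{-2}$. So $u(t)\in L^2$.

\emph{Uniqueness.} Let $\tilde u$ be a mild solution satisfying (a) and (b). Then $\tilde u\in X_1$, so $\tilde w=\tilde u-a=B(\tilde u,\tilde u)$ belongs to $X_2$. We claim that the $X_1$ norm of $\tilde w$ on $(0,T')$ tends to $0$ as $T'\to0$.

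If not, there are $c>0$ and points $(t_k,x_k)$, with $t_k\to0$, at which $\sqrt t\,|\tilde w|\ge c\rho$. Because $\tilde w\in X_2$, the numbers $\rho(t_k,x_k)$ are bounded below, so $d(x_k)/\sqrt{t_k}$ is bounded. Let $\tilde u_k$ be the zooms of $\tilde u$ at these points. By (K2), a subsequence converges to some $U$, together with its gradient, locally uniformly on $(0,1]\times\RR^3$. Let $a_\infty$ be the Oseen column given by Lemma \ref{lem:limit}. Corollary \ref{cor:bil}(ii) shows that
$$
U\in X_1,\qquad U=a_\infty+B(U,U),\qquad B(U,U)(1,0)\ne0 .
$$
By (b) and \eqref{eq:tangent}, $(e\cdot\nabla)U=0$. In view of \eqref{eq:BTheta}, the function $w=U-a_\infty$ satisfies the hypotheses of Lemma \ref{lem:2D} with $\kappa=1$. Thus $U=a_\infty$ and $B(U,U)=0$. This contradiction proves the claim.

By Lemma \ref{lem:basic}, $\|\tilde u-a\|_{Y_{T'}}\le\eps_0$ for small $T'$. Theorem \ref{thm:main} shows that all solutions satisfying (a) and (b) agree near $t=0$. Forward uniqueness then gives agreement on the whole common interval.
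\end{proof}

\begin{rem}\rm
The constant $\delta$ in Theorem \ref{thm:main} comes from a compactness argument and is not explicit. In particular, the theorem does not cover a corner of fixed angle when the circulation is arbitrarily large. We also do not know whether condition (b) can be dropped from Theorem \ref{thm:C1}.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AGKR} D. Albritton, J. Guillod, M. Korobkov and X. Ren, \emph{Forward self-similar solutions to the 2D Navier--Stokes equations}, arXiv:2601.03161.

\bibitem{BGH} J. Bedrossian, P. Germain and B. Harrop-Griffiths, \emph{Vortex filament solutions of the Navier--Stokes equations}, Comm. Pure Appl. Math. 76 (2023).

\bibitem{BG} J. Bedrossian and W. Golding, \emph{Uniqueness criteria for the Oseen vortex in the 3d Navier--Stokes equations}, Comm. Partial Differential Equations 46 (2021).

\bibitem{CP} M. P. Coiculescu and S. Palasek, \emph{Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data}, arXiv:2503.14699.

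\bibitem{DG} A.-L. Dalibard and Th. Gallay, \emph{Viscous evolution of a point vortex in a half-plane}, arXiv:2603.21796.

\bibitem{FS} H. Feng and V. \v{S}ver\'ak, \emph{On the Cauchy problem for axi-symmetric vortex rings}, Arch. Ration. Mech. Anal. 215 (2015).

\bibitem{GG} I. Gallagher and Th. Gallay, \emph{Uniqueness for the two-dimensional Navier--Stokes equation with a measure as initial vorticity}, Math. Ann. 332 (2005).

\bibitem{GaM} Th. Gallay and Y. Maekawa, \emph{Three-dimensional stability of Burgers vortices}, Comm. Math. Phys. 302 (2011).

\bibitem{GS} Th. Gallay and V. \v{S}ver\'ak, \emph{Uniqueness of axisymmetric viscous flows originating from circular vortex filaments}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

\bibitem{GW} Th. Gallay and C. E. Wayne, \emph{Global stability of vortex solutions of the two-dimensional Navier--Stokes equation}, Comm. Math. Phys. 255 (2005).

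\bibitem{GH} F. Gancedo and A. Hidalgo-Torn\'e, \emph{On the Cauchy problem for 3D Navier--Stokes helical vortex filament}, Adv. Math. (2025).

\bibitem{GiM} Y. Giga and T. Miyakawa, \emph{Navier--Stokes flow in $\RR^3$ with measures as initial vorticity and Morrey spaces}, Comm. Partial Differential Equations 14 (1989).

\bibitem{He} D. Henry, \emph{Geometric Theory of Semilinear Parabolic Equations}, Lecture Notes in Math. 840, Springer, 1981.

\bibitem{JS} T. Jakubowski and G. Serafin, \emph{Stable estimates for source solution of critical fractal Burgers equation}, Nonlinear Anal. 130 (2016).

\bibitem{KNSS} G. Koch, N. Nadirashvili, G. Seregin and V. \v{S}ver\'ak, \emph{Liouville theorems for the Navier--Stokes equations and applications}, Acta Math. 203 (2009).

\bibitem{KT} H. Koch and D. Tataru, \emph{Well-posedness for the Navier--Stokes equations}, Adv. Math. 157 (2001).

\bibitem{LL} G. L\'evy and Y. Liu, \emph{Uniqueness of axisymmetric viscous flows originating from positive linear combinations of circular vortex filaments}, arXiv:1801.10353.

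\bibitem{Si} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations 5 (1997).

\end{thebibliography}

\end{document}
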